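\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Cp}{\mathsf{cap}}

\title{Heavy Hitters for Convex Gauges and\\
Empirical Risk Minimization with Large Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In its block form, \emph{empirical risk minimization} (ERM) takes convex bodies
$K_i\subseteq\R^{n_i}$ of total dimension $n$, a matrix $A\in\R^{n\times d}$ and vectors $b,c$,
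and minimizes $c^\top x$ over $x\in K_1\times\dots\times K_m$ with $A^\top x=b$.
Liu, Peng, Tang, Weng and Yang solve it to high accuracy in time $\Ot(nd+d^6\sqrt n)$ when
each $K_i$ comes with a self-concordant barrier and the block size $k=\max_i n_i$ is constant.
For larger blocks their bound is multiplied by a polynomial in $k$.

We remove both hypotheses. Given only membership oracles, we solve ERM in time
\[
\Ot\big(k^{\zeta}\,nd+nk^{O(1)}+(dk)^{O(1)}\big)\qquad\text{for every fixed }\zeta>0,
\]
where $\Ot$ hides only logarithms. Thus the exponent of the block size in the leading term can be
made arbitrarily small. The main tool is a heavy hitter sketch for the gauges of arbitrary convex
bodies. A second algorithm runs in time $\Ot(k^{O(1)}(nd+d^4))$. For constant $k$ and dense $A$
this is nearly linear once $n\ge d^3$, compared with $n\ge d^{10}$ before.
\end{abstract}

\tableofcontents

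\section{Introduction}

Many estimation problems minimize a sum $\sum_{i=1}^m f_i(A_iy-c_i)$ over $y\in\R^d$, where each
convex loss $f_i$ sees a few linear measurements of $y$. Passing to convex conjugates, as in
\cite{LSZ19,LPT25}, gives an instance of
\begin{equation}\label{eq:erm}
\OPT=\min\{c^\top x: x\in K,\ A^\top x=b\},\qquad K=K_1\times\dots\times K_m .
\end{equation}
Here $K_i\subseteq\R^{n_i}$ is a convex body, $n=\sum_i n_i$ and $A\in\R^{n\times d}$. We call
$k=\max_i n_i$ the \emph{block size}, and we are interested in tall instances, where $n$ is much
larger than $d$.

Scalar losses give $k=2$. Group norms, vector-valued predictions, semidefinite blocks and Lov\'asz
extensions of submodular functions give larger blocks, sometimes with no convenient barrier. This
paper asks how much the block size adds to the cost $nd$ of reading the data.

\subsection{ERM, Linear Programming, and the Block Size}

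Tall linear programs can be solved in time $\Ot(nd+d^{2.5})$ \cite{BLSS20,BLL21}. These algorithms
combine the interior point method (IPM) of Lee and Sidford \cite{LS14} with heavy hitter sketches.
For square programs, Jiang, Kyng and Z\"ocklein \cite{JKZ26} recently reached time
$n^{\omega+o(1)}$ for any value of the matrix multiplication exponent $\omega$. Song and Zhang
\cite{SZ26} extended the Lee--Sidford barrier to semidefinite programs.

For ERM with barriers and constant $k$, Lee, Song and Zhang \cite{LSZ19} obtained the current matrix
multiplication time. Jiang, Li, Sidford and Zhang \cite{JLSZ26} derandomized that bound, and gave a
faster algorithm when each loss depends on two coordinates. The work closest to ours is by Liu, Peng,
Tang, Weng and Yang \cite{LPT25}. Their running time $\Ot(nd+d^6\sqrt n)\le\Ot(nd+d^{11})$ is, to our
knowledge, the best available for general tall instances. It also assumes barriers and constant $k$,
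and the authors note that the dependence on $k$ is otherwise polynomial.

Without barriers one can use a cutting plane method \cite{Vai96,LSW15}, which makes $\Ot(d)$ passes
over $A$. Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJL22} combine cutting planes with an IPM to make
the number of oracle calls nearly linear, but not the running time.

\subsection{Our Results}

Let $\MM(p,q,r)$ be the cost of multiplying a $p\times q$ matrix by a $q\times r$ matrix, and let
$\B$ be the Euclidean unit ball. We count arithmetic operations. The notation $\Ot$ hides
polylogarithmic factors in $n,d,\kappa,1/\eps$, and \emph{no} power of $k$. Our main theorem says that,
up to lower-order terms, tall ERM costs as much as changing the basis of each block.

\begin{theorem}\label{thm:main}
Consider a feasible instance of \eqref{eq:erm} in which:
\begin{enumerate}
\item each $K_i$ is given by a membership oracle running in time $k^{O(1)}$ and a point $o_i$ with
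$o_i+\kappa^{-1}\B\subseteq K_i\subseteq[-\kappa,\kappa]^{n_i}$;
\item the entries of $A,b,c$ have absolute value at most $\kappa$.
\end{enumerate}
For $\eps\in(0,1)$, a randomized algorithm finds, with high probability, a point $x\in K$ with
$c^\top x\le\OPT+\eps$ and $\|A^\top x-b\|_2\le\eps$, in time
\begin{equation}\label{eq:budget}
\Ot\Big(\sum_{i=1}^m\MM(n_i,n_i,d)+nk^{O(1)}+(dk)^{O(1)}\Big).
\end{equation}
If in addition $A^\top A\succeq\kappa^{-1}I$ and some feasible point has distance at least $1/\kappa$
from the boundary of $K$, then the output satisfies $A^\top x=b$ exactly.
\end{theorem}

Lotti and Romani \cite{LR83} showed that for each $\zeta>0$ there is a $t$ with
$\MM(\nu,\nu,\nu^t)=O(\nu^{t+1+\zeta})$. Splitting the $d$ columns into groups of $\nu^t$ gives
$\MM(\nu,\nu,d)=O(\nu^{1+\zeta}d+\nu^{t+1+\zeta})$. Hence \eqref{eq:budget} is at most
\[
\Ot\big(k^\zeta nd+nk^{O_\zeta(1)}+(dk)^{O(1)}\big).
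\]
We do not optimize the additive polynomial. For small blocks the following bound is better.

\begin{theorem}\label{thm:small}
The guarantees of Theorem~\ref{thm:main} can also be achieved in time $\Ot(k^{O(1)}(nd+d^4))$.
\end{theorem}

For constant $k$ this replaces the term $d^6\sqrt n$ of \cite{LPT25} by $d^4$. The oracle model covers
sets given by a barrier and its minimizer: the barrier is finite exactly on the interior, and an
affine change of variables turns its Dikin ellipsoid into the required inner ball.

Theorem~\ref{thm:main} rests on a data structure. For a convex body $P\subseteq\R^\nu$ with $\nu\ge2$,
write $h_P(z)=\max_{u\in P}z^\top u$ and $\|z\|_P=\inf\{t>0:z\in tP\}$. With $g$ a standard Gaussian
vector, call $P$ \emph{$R$-round} if
\[
0.9\,\B\subseteq P\subseteq O(R)\,\B,\qquad \E\,h_P(g)=O(R\log^2\nu),\qquad \E\|g\|_P=O(\log\nu).
\]

\begin{theorem}\label{thm:gauge}
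Let $R\ge k$ and $\alpha\in(0,1)$. For each $i$, let $B_i\in\R^{n_i\times d}$, and let $P_i$ be an
$R$-round body with a membership oracle. After preprocessing in time $\Ot(\sum_i\MM(n_i,n_i,d))$, a
data structure answers the following query. Given $w\in\R^d$ and $s\ge1$ with
$\sum_i h_{P_i}(B_iw)\le s$, it returns
\[
\{i: h_{P_i}(B_iw)\ge\alpha R\}
\]
in time $\Ot(\alpha^{-1}s\,(d+k^{O(1)}))$. This holds with high probability for polynomially many
adaptive queries. Here $\Ot$ also hides powers of $\log R$.
\end{theorem}

The ideal bound for ERM would be $\Ot(nd+nk^{O(1)}+d^\omega)$, and we do not prove it. Our leading
term exceeds $nd$ by the overhead of rectangular matrix multiplication, and our additive terms are
larger than those known for linear programs.

\section{Preliminaries}

\subsection{General Notation}

We write $\|\cdot\|$ for the Euclidean norm and $\|z\|_H=(z^\top Hz)^{1/2}$. Subscripts $i$ denote
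restriction to the $i$-th block. Put $L=\lceil\log_2(2nd\kappa/\eps)\rceil$. A positive number is
\emph{moderate} if it lies between $2^{-O(L)}$ and $2^{O(L)}$. ``Whp'' means with probability
$1-2^{-CL}$ for a constant $C$ of our choice. For $y\in\R^d$ let
\[
\bar y=(y,1),\qquad \bar A_i=[A_i,\,-c_i],\qquad \theta_i(y)=\bar A_i\bar y=A_iy-c_i .
\]

\subsection{Entropic Smoothing}

For a convex body $Q\subseteq\R^\nu$ define
\[
\psi_Q(\theta)=\log\Big(\frac1{\operatorname{vol}Q}\int_Q e^{\theta^\top u}\,du\Big).
\]
Its gradient and Hessian are the mean and covariance of the distribution $\pi_{Q,\theta}$ on $Q$ with
density proportional to $e^{\theta^\top u}$. Its conjugate is the entropic barrier \cite{BE15}.
Lemmas~\ref{lem:psi}, \ref{lem:hh} and \ref{lem:peel} are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:psi}
Let $\psi=\psi_Q$, $p=\nabla\psi(\theta)$, $\Sigma=\nabla^2\psi(\theta)$, $z\in\R^\nu$ and
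$\rho=\|z\|_\Sigma$.
\begin{enumerate}
\item[(a)] $h_Q(\theta)-1-\nu\log(1+\|\theta\|\operatorname{diam}Q)\le\psi(\theta)\le h_Q(\theta)$,
and $h_Q(\theta)-\theta^\top p\le\nu$.
\item[(b)] $\psi(\theta+z)-\psi(\theta)-p^\top z\ge\rho-\log(1+\rho)$. If $\rho\le1/2$, then the left
side is at most $\rho^2$, and
\[
\|\nabla\psi(\theta+z)-p\|_{\Sigma^{-1}}\le\frac{\rho}{1-\rho},\qquad
(1-\rho)^2\Sigma\preceq\nabla^2\psi(\theta+z)\preceq(1-\rho)^{-2}\Sigma .
\]
\item[(c)] $p+\Sigma^{1/2}\B\subseteq Q$.
\item[(d)] $\psi(\theta+z)\le\psi(\theta)+h_Q(z)-\min\{\rho/2,1/4\}$.
\end{enumerate}
\end{lemma}

A \emph{$\xi$-rounding} of $\pi_{Q,\theta}$ is a pair $(\tilde p,M)$, with $M$ symmetric positive
definite, such that $\|\tilde p-p\|_{\Sigma^{-1}}\le\xi$ and
$e^{-\xi}\Sigma\preceq M^2\preceq e^{\xi}\Sigma$.

\begin{lemma}[\cite{GLS88,LV06}]\label{lem:local}
Let $Q\subseteq\R^\nu$ have a membership oracle and known inner and outer balls of moderate radius.
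\begin{enumerate}
\item[(a)] A $2^{O(L)}$-Lipschitz concave function can be maximized over $Q$, to any moderate additive
error, with $\poly(\nu,L)$ operations, evaluations and oracle calls.
\item[(b)] If $\|\theta\|\le2^{O(L)}$, then $\poly(\nu,L,1/\xi)$ operations and oracle calls give, whp,
a $\xi$-rounding of $\pi_{Q,\theta}$ and the value $\psi_Q(\theta)$ to within $\xi$.
\end{enumerate}
\end{lemma}

The rounding in (b) comes from the empirical moments of a sample. We track the errors in (b), but write
the results of (a) as exact. They enter only through comparisons with moderate slack, and an approximate
maximizer still gives a valid affine lower bound.

We use four facts from convex geometry.

\begin{lemma}\label{lem:geom}
Let $X$ be an isotropic log-concave vector in $\R^\nu$, $\nu\ge2$, and let
$m_X(z)=(\E|z^\top X|^\nu)^{1/\nu}$.
\begin{enumerate}
\item[(a)] (Borell, see \cite{BGVV14}.) $m_X(z)=O(\nu\|z\|)$.
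\item[(b)] (E.~Milman \cite{Mil15}.) $\E\,m_X(g)=O(\nu\log^2\nu)$.
\item[(c)] (Bizeul--Klartag \cite{BK25}.) $\E\|g\|_P=O(\log\nu)\,\E\|X\|_P$ for every convex body $P$
with $0$ in its interior, symmetric or not.
\item[(d)] (Low $M^*$ estimate \cite{PT86,Gor88}.) Let $Z$ be a symmetric convex body and $G$ a
$j\times\nu$ standard Gaussian matrix. With probability $1-e^{-\Omega(j)}$, every $e\in Z\cap\ker G$ has
$\|e\|=O(\E\,h_Z(g)/\sqrt j)$.
\end{enumerate}
\end{lemma}

\subsection{Cutting Planes}

\begin{lemma}[\cite{Vai96,LSW15}]\label{lem:cp}
Let $\Y\subseteq\R^d$ be a ball of moderate radius, and let $\delta$ be moderate. There is an algorithm
that proposes a point $v\in\Y$, waits for a \emph{cut}, and then proposes the next point in time
$\Ot(d^3)$. A cut is a $2^{O(L)}$-Lipschitz affine function $\ell$ with $\ell(v)\ge0$. The algorithm
halts after $\Ot(d)$ cuts, and then no $y\in\Y$ satisfies $\ell(y)\le-\delta$ for all of them.
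\end{lemma}

This is the usual guarantee, since near such a $y$ a ball of moderate radius would survive all cuts.

\subsection{Heavy Hitters and Leverage Score Peeling}

In the next two lemmas, $B_i$ has $n_i$ rows and at most $d+1$ columns. The first is a standard hashing
sketch.

\begin{lemma}\label{lem:hh}
There is a data structure with initialization time $\Ot(nd)$ that can replace a matrix $B_i$ in time
$\Ot(n_id)$. Given $w$ and $s\ge1$ with $\sum_i\min\{1,\|B_iw\|\}\le s$, it lists $\Ot(s)$ indices in
time $\Ot(sd)$. If the operations do not depend on its random bits, then whp the list contains every
$i$ with $\|B_iw\|\ge1$.
\end{lemma}

As in \cite{BLSS20,LPT25}, we always filter the list by a test that does not use the sketch. Until the
first failure, the execution then agrees with one that applies the test to every block. That execution
is independent of the sketch, so adaptive use is legitimate.

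The second lemma is a version of the outlier removal of Dunagan and Vempala \cite{DV04}.

\begin{lemma}[Peeling]\label{lem:peel}
Given matrices $B_i$ with $n'$ rows in total and $s\ge1$, one can compute whp, in time
$\Ot(n'd+d^3)$, a set of $\Ot(ds)$ \emph{peeled} indices and a matrix $H\succeq0$ such that:
\begin{enumerate}
\item[(a)] $\|B_iw\|\le\|w\|_H$ for all $w$ and all $i$ that are not peeled;
\item[(b)] $\|w\|_H\le1$ whenever $\sum_i\min\{1,\|B_iw\|^2\}\le s$ and $\max_i\|B_iw\|\le2^{O(L)}$.
\end{enumerate}
\end{lemma}

\section{Overview}

\subsection{Dual Setup}

Both algorithms work with $y$ alone. Let $\Y$ be a ball of moderate radius centered at $0$, let
$h_i=h_{K_i}$, and define
\[
\Lambda(x,y)=x^\top(Ay-c)-b^\top y,\qquad
f(y)=\max_{x\in K}\Lambda(x,y)=\sum_i h_i(\theta_i(y))-b^\top y,\qquad f^*=\min_\Y f .
\]
Lemma~\ref{lem:final} reduces \eqref{eq:erm} to minimizing $f$ over $\Y$ to a moderate additive error
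$\delta$. The reduction adds a coordinate to each block, so we assume $n_i\ge2$.

\subsection{Overview of the Long-Step Method}

Fast IPMs reread a block whenever it has moved a small constant distance in its local Euclidean norm.
Reading a block costs $kd$, and the number of readings grows with $k$. We instead fix the local
geometry for an entire long step, in which the duality gap halves.

During a step, most bodies $K_i$ are replaced by a deep cap $Q_i$ in the current direction. The
smoothed support functions of these caps are regular enough to be summed by uniform sampling. Blocks
for which the cap becomes inaccurate are \emph{retired} to a small working set and handled
individually, in the spirit of Clarkson's algorithm \cite{Cla95}.

A cutting plane method proposes points $v_t$ that are good for this relaxation. They may jump around,
and we cannot check each of them against every block. We only check their running average. Every good
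point has total size $\Ot(n)$ in the gauges defined by the caps. This is an analogue of the $\ell_1$
stability of long steps in linear programming, also used in \cite{JKZ26}. The average therefore moves a
total of $\Ot(n)$ in these gauges, whatever the points $v_t$ are.

\subsection{Overview of the Heavy Hitters for Gauges}

Theorem~\ref{thm:gauge} charges $\Ot(d)$, rather than $kd$, per unit of movement. Suppose a block moves
by $z$ with $h_P(z)=N$. From $j$ Gaussian measurements, convex programming recovers $z$ to Euclidean
error $\Ot(N/\sqrt j)$. Another $j$ measurements turn this error into essentially Gaussian noise of size
$\Ot(N/j)$ per coordinate, as in the debiased Lasso \cite{JM14}. For a round body such noise is harmless
once $j$ exceeds $N$ by a polylogarithmic factor. Caps of arbitrary convex bodies are round in suitable
coordinates, by the theorems of Milman and of Bizeul and Klartag.

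\subsection{Overview of the Algorithm for Small Blocks}

Theorem~\ref{thm:small} uses dual averaging \cite{Nes09} with the potential $\sum_i\psi_{K_i}$. As in
the $\ell_1$ IPMs for flows \cite{CKL25,BCK24}, a direction is accepted only if its potential decrease
pays for the sum of the local distances moved. The optimum of $f$ is an acceptable direction at all
times. A cutting plane method can therefore supply the directions, changing them only $\Ot(d)$ times.

\section{A Single Long Step for ERM}\label{sec:step}

Set $R=C(dkL)^2$ for a large constant $C$. We assume $n\ge dR$, since otherwise a cutting plane method
minimizes $f$ directly in time $\Ot((dk)^{O(1)})$.

\subsection{Geometry of Caps}

Write $\Cp(Q,\theta,r)=\{u\in Q:\theta^\top u\ge h_Q(\theta)-r\}$.

\begin{lemma}\label{lem:cap}
Let $Q\subseteq\R^\nu$ be a convex body, and let $p,\Sigma$ be the mean and covariance of
$\pi_{Q,\theta}$.
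\begin{enumerate}
\item[(a)] $\Cp(Q,\theta,\nu)\subseteq p+O(\nu)\Sigma^{1/2}\B$.
\item[(b)] Let $K'\supseteq Q$ be a convex body with $\Cp(K',\theta,\nu)\subseteq Q$. Let $R\ge2\nu$,
and let $(\tilde p,M)$ be a $0.01$-rounding of $\pi_{Q,\theta}$. Then
$M^{-1}(\Cp(K',\theta,R)-\tilde p)$ is $R$-round, and $h_{K'}(\theta)-\theta^\top\tilde p\le2\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\sim\pi_{Q,\theta}$ and $m(z)=(\E|z^\top(X-p)|^\nu)^{1/\nu}$. Fix $u\in\Cp(Q,\theta,\nu)$ and put
$X'=(X+u)/2$. At the point $(x+u)/2$ with $x\in Q$, the density of $X'$ divided by that of $X$ is
$2^\nu e^{\theta^\top(x-u)/2}\le4^\nu$. Since $u-p=2(X'-p)-(X-p)$, Minkowski's inequality gives
\begin{equation}\label{eq:smallcap}
|z^\top(u-p)|\le9\,m(z)\quad\text{for all }z .
\end{equation}
With Lemma~\ref{lem:geom}(a), this proves (a).

For (b), let $D(u)=h_{K'}(\theta)-\theta^\top u$ and $Q'=\Cp(K',\theta,R)$. The hypothesis implies that
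$Q$ and $K'$ have the same cap of depth $\nu$. Hence $D(p)=\E D(X)\le\nu$ by Lemma~\ref{lem:psi}(a).
The affine function $D$ is nonnegative on the ellipsoid $p+\Sigma^{1/2}\B\subseteq Q$, so by symmetry it
is at most $2\nu$ there. This ellipsoid therefore lies in $Q'$, and $D(\tilde p)\le2\nu$.

Shrinking $Q'$ by the factor $\nu/R$ towards a maximizer of $\theta$ maps it into the cap of depth
$\nu$. So \eqref{eq:smallcap} gives $h_{Q'-p}\le(18R/\nu)\,m$. By Lemma~\ref{lem:geom}(a,b),
\[
Q'-p\subseteq O(R)\Sigma^{1/2}\B,\qquad \E\,h_{Q'-p}(\Sigma^{-1/2}g)=O(R\log^2\nu).
\]
For $u\in K'$ and $t=(1+D(u)/\nu)^{-1}$ we have $D(p+t(u-p))\le2\nu\le R$. Thus
$\E\|X-p\|_{Q'-p}\le1+\E D(X)/\nu\le2$, and Lemma~\ref{lem:geom}(c) gives
$\E\|\Sigma^{1/2}g\|_{Q'-p}=O(\log\nu)$.

It remains to pass from $(p,\Sigma^{1/2})$ to $(\tilde p,M)$. We have
$0.99(Q'-p)\subseteq Q'-\tilde p\subseteq1.01(Q'-p)$. Also, the Gaussian mean of a convex function is
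monotone in the covariance. So each bound changes by a factor of at most $1.02$.
\end{proof}

\subsection{Well-Centered States and Relaxations}

A \emph{state} at a moderate scale $\mu$ consists of points $y_0,\tilde y\in\Y$, a number $V_0$, a set
$I\subseteq[m]$ of \emph{light} blocks, and a pair $(p_i,M_i)$ for each $i\in I$. Put $\Gamma=\mu nL$.
For $i\in I$ define
\[
D_i(u)=h_i(\theta_i(y_0))-\theta_i(y_0)^\top u,\qquad
Q_i=\{u\in K_i:D_i(u)\le R\mu\},\qquad P_i=M_i^{-1}(Q_i-p_i).
\]
Shrinking the inner ball of $K_i$ towards a minimizer of $D_i$ gives a ball of moderate radius in
$Q_i$. So Lemma~\ref{lem:local} applies to $Q_i$.

\begin{definition}\label{def:state}
The state is \emph{well-centered} if the following hold, for constants $C_1,C_2$ fixed in
Section~\ref{sec:recenter}.
\begin{enumerate}
\item (Geometry) For $i\in I$, the body $P_i$ is $R$-round and $D_i(p_i)\le2k\mu$.
\item (Gap) For all $x\in K$, $\ \Lambda(x,\tilde y)+\frac34\sum_{i\in I}D_i(x_i)\le f^*+C_1\Gamma$.
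\item (Certificate) Some $x\in K$ has $\min_{y\in\Y}\Lambda(x,y)\ge f^*-C_2\Gamma$ and
$\|M_i^{-1}(x_i-p_i)\|\le0.1$ for all $i\in I$.
\item (Value) $|V_0-f^*|\le C_2\Gamma$.
\end{enumerate}
\end{definition}

The certificate is never computed. The gap condition implies $f(\tilde y)\le f^*+C_1\Gamma$. The rest
of the section proves the following.

\begin{lemma}[Long step]\label{lem:step}
Suppose we are given a well-centered state at scale $\mu$ with $m-|I|=\Ot(ndk/R)$. In time
\eqref{eq:budget} we can compute whp a well-centered state at scale $\mu/2$, whose light set
$I'\subseteq I$ satisfies $|I\setminus I'|=\Ot(ndk/R)$.
\end{lemma}

For $i\in I$ let $B_i=M_i\bar A_i/\mu$ and $N_i(w)=h_{P_i}(B_iw)$. The function $N_i$ is sublinear, and
\begin{equation}\label{eq:N}
\mu N_i(\bar y)=h_{Q_i}(\theta_i(y))-p_i^\top\theta_i(y),\qquad
0.9\|B_iw\|\le N_i(w)\le O(R)\|B_iw\| .
\end{equation}
Call $y$ \emph{safe} for $i$ if $N_i(\bar y)\le R/8$. We use two convex lower bounds on $h_i$:
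\[
\phi_i(\theta)=\frac\mu2\,\psi_{Q_i}\Big(\frac{2\theta}\mu\Big),\qquad
\chi_i(\theta)=\max_{u\in K_i}\Big\{\theta^\top u-\frac14\max\{0,D_i(u)-R\mu\}\Big\}.
\]
For a set $W\subseteq I$ of \emph{retired} blocks, define
\[
F_W(y)=\sum_{i\in I\setminus W}\phi_i(\theta_i(y))+\sum_{i\in W}\chi_i(\theta_i(y))
+\sum_{i\notin I}h_i(\theta_i(y))-b^\top y,\qquad F_W^*=\min_\Y F_W .
\]

\begin{lemma}\label{lem:relax}
Let $y\in\Y$ and $i\in I$, and evaluate the functions in (a) and (b) at $\theta=\theta_i(y)$.
\begin{enumerate}
\item[(a)] $h_{Q_i}-O(\mu n_iL)\le\phi_i\le h_{Q_i}\le\chi_i\le h_i$. In particular $F_W\le f$, and
$F_W$ increases with $W$.
\item[(b)] If $y$ is safe for $i$, then $\chi_i=h_{Q_i}\le\phi_i+O(\mu n_iL)$.
\item[(c)] $F_W(y)\ge f^*-O(\Gamma)+\frac\mu2\sum_{i\in I}N_i(\bar y)$ for every $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:psi}(a) and the definitions.

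For (b), take $u\in K_i\setminus Q_i$. Let $u'$ be the point between $p_i$ and $u$ with
$D_i(u')=R\mu$. Since $D_i(p_i)\le R\mu/2$ and $\theta^\top(u'-p_i)\le R\mu/8$,
\[
\theta^\top(u-u')=\frac{D_i(u)-R\mu}{R\mu-D_i(p_i)}\,\theta^\top(u'-p_i)\le\frac{D_i(u)-R\mu}4 .
\]
So $u'\in Q_i$ is at least as good as $u$ in the definition of $\chi_i$.

For (c), let $x$ be the certificate. For $i\in I$, \eqref{eq:N} gives
$h_{Q_i}(\theta)-x_i^\top\theta\ge\mu N_i(\bar y)-0.1\mu\|B_i\bar y\|\ge\frac\mu2N_i(\bar y)$.
For the other blocks, $h_i(\theta)\ge x_i^\top\theta$. Sum these inequalities, and use (a) and
$\Lambda(x,y)\ge f^*-C_2\Gamma$.
\end{proof}

\subsection{Minimizing the Relaxation}

\begin{lemma}\label{lem:lazy}
Under the hypotheses of Lemma~\ref{lem:step}, in time \eqref{eq:budget} we can compute whp a set
$W\subseteq I$ of size $\Ot(n/R)$, a point $y_1\in\Y$ that is safe for all $i\in I\setminus W$, and a
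number $V_1$, such that
\[
F_W(y_1)\le F_W^*+\Delta,\qquad |V_1-F_W^*|\le\Delta,\qquad\text{where }
\Delta=\Theta\Big(\frac{\mu n}R+\mu L\sum_{i\in W}n_i\Big).
\]
The constant in $\Delta$ does not depend on $C_1,C_2$.
\end{lemma}

\begin{proof}
Let $\Delta_0=\mu n/R$. By Lemma~\ref{lem:relax}, from $V_0$ we get an interval $[V_-,V_+]$ of length
$O(\Gamma)$ with $V_-\le F_W^*\le V_+-2\Delta_0$ for all $W$. The same lemma gives $S=\Theta(nL)$,
$S\ge n$, such that for all $W$ and all $y\in\Y$,
\begin{equation}\label{eq:promise}
F_W(y)\le V_++\Delta_0\quad\Longrightarrow\quad\sum_{i\in I}N_i(\bar y)\le S .
\end{equation}
Let $\tau=dR$. Apply Lemma~\ref{lem:peel} to $(B_i)_{i\in I}$ with $s=2S/\tau$, and initialize $W$ to
the $\Ot(n/R)$ peeled blocks. From now on $W$ only grows. Applying the lemma to $w=\bar y/\tau$ and
using \eqref{eq:N}, we have
\begin{equation}\label{eq:H}
B_i^\top B_i\preceq H\ \text{ for }i\in I\setminus W,\qquad
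\sum_{i\in I}N_i(\bar y)\le S\ \Longrightarrow\ \|\bar y\|_H\le\tau .
\end{equation}

\paragraph{Approximate tangents.}
Let $\mathcal E=\{y\in\Y:\|\bar y\|_H\le2\tau\}$. Given $v\in\mathcal E$, we compute an affine function
$\ell_v$ that whp is within $\Delta_0$, on all of $\mathcal E$, of a supporting affine function of
$F_W$ at $v$.

Blocks outside $I\setminus W$ are evaluated individually by Lemma~\ref{lem:local}(a). For
$i\in I\setminus W$, let $x_i=\nabla\phi_i(\theta_i(v))\in Q_i$. The tangent of
$\phi_i\circ\theta_i$ at $v$ is
\[
y\mapsto p_i^\top\theta_i(y)+\mu\,u_i^\top B_i\bar y+a_i,\qquad
u_i=M_i^{-1}(x_i-p_i)\in P_i,\quad a_i=\phi_i(\theta_i(v))-x_i^\top\theta_i(v).
\]
We maintain the sum of the first terms exactly. By Lemma~\ref{lem:relax}(a) and $\phi_i(0)=0$, we have
$-O(\mu kL)\le a_i\le0$. By \eqref{eq:H}, $u_i^\top B_i=z_i^\top H^{1/2}$ for some $z_i$ with
$\|z_i\|=O(R)$. So it suffices to estimate the averages of $a_i/\mu$ and of each coordinate of $z_i$ to
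within $1/\poly(d,R)$. By Hoeffding's inequality, a fresh uniform sample of $\Ot((dk)^{O(1)})$ blocks
does this.

For the sampled blocks we use Lemma~\ref{lem:local}(b). By Lemma~\ref{lem:psi}(c), a $\xi$-rounding
gives $u_i$ to within $O(R\xi)$. Each tangent is then known to within $O(\mu R\tau\xi)$ on
$\mathcal E$, so $\xi=1/\poly(d,R)$ is enough.

\paragraph{Accepted points.}
A \emph{trial} has a target $V\in[V_-,V_+]$ and uses one instance of Lemma~\ref{lem:cp}. Its current
proposal $v$ is tested as follows.
\begin{itemize}
\item If $v\notin\mathcal E$, cut with $y\mapsto\bar v^\top H\bar y/\|\bar v\|_H-2\tau$.
\item If $v\in\mathcal E$ and $\ell_v(v)\ge V$, cut with $\ell_v-V$.
\item Otherwise \emph{accept} $v$. It remains the current proposal.
\end{itemize}
An accepted point has $F_W(v)\le V+\Delta_0$, so \eqref{eq:promise} applies to it.

If the cutting plane method halts, the trial \emph{fails}, and then $F_W^*>V-2\Delta_0$. Indeed,
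otherwise a minimizer $y$ of $F_W$ has $\|\bar y\|_H\le\tau$. Since $F_W$ has only increased during the
trial, every cut is at most $-\min\{\tau,\Delta_0\}$ at $y$, which contradicts Lemma~\ref{lem:cp}.

\paragraph{Averaging.}
By \eqref{eq:N} and \eqref{eq:H}, an accepted point has $N_i(\bar v)=O(R\tau)$ for $i\in I\setminus W$.
Choose a power of two $T=\Ot(\tau)$ such that, with $\alpha=1/(8(\log_2T+2))$, this bound is at most
$\alpha RT$. Our choice of $R$ ensures $\alpha R\ge2k$. Build the data structure of
Theorem~\ref{thm:gauge} on $(B_i,P_i)_{i\in I}$.

The trial starts from $y^{(0)}=y_0$ and runs $E=\Theta(L)$ epochs. Epoch $e$ performs the following for
$t=1,\dots,T$.
\begin{enumerate}
\item Test proposals against the current $W$ until one is accepted, and call it $v_t$.
\item For each $2^j$ dividing $t$, query $w=\frac1T\sum_{t-2^j<t'\le t}\bar v_{t'}$ with
$s=1+2^jS/T$. Add to $W$ every $i$ with $N_i(w)\ge\alpha R$.
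\end{enumerate}
It then sets $y^{(e)}=\frac12y^{(e-1)}+\frac1{2T}\sum_tv_t$. A trial that does not fail returns
$y^{(E)}$. The queries are valid because $\sum_{i\in I}N_i(w)\le2^jS/T$, by sublinearity and
\eqref{eq:promise}.

\paragraph{Safety.}
We have $N_i(\bar y_0)=D_i(p_i)/\mu\le\alpha R$. The query that covers a whole epoch then shows, by
induction, that $N_i(\bar y^{(e)})\le\alpha R$ whenever $i\in I\setminus W$ after epoch $e$.

Now suppose that $i\in I\setminus W$ when the $t$-th point of epoch $e$ is accepted. The range
$1,\dots,t-1$ splits into at most $\log_2T$ windows that were queried without retiring $i$. Hence
\[
N_i\Big(\bar y^{(e-1)}+\frac1T\sum_{t'\le t}\bar v_{t'}\Big)\le(1+\log_2T+1)\,\alpha R=\frac R8 .
\]
The last coordinate of this vector is at least $1$. So the corresponding weighted average of
$y^{(e-1)},v_1,\dots,v_t$ is safe for $i$.

\paragraph{The value of the output.}
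Number all steps of the trial consecutively, and write its output as $y=\sum_{t\ge0}\lambda_tv_t$, with
$v_0=y_0$ and $\lambda_0=2^{-E}$. Let $W_t$ be the retired set when $v_t$ was accepted, with $W_0$ the
set at the start of the trial. Let $W$ be the retired set after \emph{all} trials.

Fix $i\in W$. The times $t$ with $i\notin W_t$ form an initial segment, of total weight $\lambda$. If
$\lambda>0$, the weighted average $y'$ over this segment is safe for $i$, as just shown. By convexity
and Lemma~\ref{lem:relax}(b),
\begin{align*}
\chi_i(\theta_i(y))&\le\lambda\chi_i(\theta_i(y'))+\sum_{t:\,i\in W_t}\lambda_t\chi_i(\theta_i(v_t))\\
&\le\sum_{t:\,i\notin W_t}\lambda_t\phi_i(\theta_i(v_t))
+\sum_{t:\,i\in W_t}\lambda_t\chi_i(\theta_i(v_t))+O(\mu n_iL).
\end{align*}
The remaining blocks need only convexity. Taking $E$ large enough to make the weight of $v_0$
negligible, we obtain
\[
F_W(y)\le\sum_t\lambda_tF_{W_t}(v_t)+O\Big(\mu L\sum_{i\in W}n_i\Big)
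\le V+2\Delta_0+O\Big(\mu L\sum_{i\in W}n_i\Big).
\]

The trial at $V_+$ succeeds. A binary search with $O(L)$ trials finds a successful target $V_1$ that is
within $\Delta_0$ of $V_-$ or of a failed target. Lower bounds stay valid as $W$ grows, so
$F_W^*\ge V_1-3\Delta_0$. The output $y_1$ of the trial at $V_1$ has the required properties.

\paragraph{Running time.}
The parameters $s$ of all queries sum to $\Ot(S+T)=\Ot(n)$. So the queries cost $\Ot(nd+nk^{O(1)})$,
and the preprocessing, including the computation of the $B_i$, fits within \eqref{eq:budget}. A window
of length $2^j$ retires at most $2^jS/(T\alpha R)$ blocks, which gives $|W|=\Ot(n/R)$.

There are $\Ot(T+d)$ tests, and their samples cost $\Ot((dk)^{O(1)})$ in total. Each of the
$\Ot(ndk/R)$ blocks outside $I\setminus W$ is evaluated once for each of the $\Ot(d)$ distinct
proposals. Since $R\ge d^2k^2$, this costs
\[
\Ot\Big(\frac{ndk}R\cdot d\cdot(kd+k^{O(1)})\Big)=\Ot(nd+nk^{O(1)}).\qedhere
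\]
\end{proof}

\subsection{Recentering}\label{sec:recenter}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Take $W,y_1,V_1$ from Lemma~\ref{lem:lazy}. Note that $\Delta$ is both $O(\Gamma)$ and
$\Ot(\mu nk/R)$. The new state has scale $\mu'=\mu/2$, value $V_1$, and points $y_1$ and
$\tilde y'=\frac14\tilde y+\frac34y_1$. For $i\in I\setminus W$, let $(p_i',M_i')$ be a $0.01$-rounding
of $\pi_{Q_i,\theta_i(y_1)/\mu'}$. We obtain $I'$ by discarding two small sets from $I\setminus W$.

\paragraph{Value.}
By safety and Lemma~\ref{lem:relax}, there is a constant $C_0$, independent of $C_1,C_2$, such that
\begin{equation}\label{eq:FI}
F_I(y_1)\le F_W^*+C_0\Gamma\le f^*+C_0\Gamma .
\end{equation}
By the definition of $\chi_i$, every $x\in K$ satisfies
\begin{equation}\label{eq:chi}
\Lambda(x,y_1)\le F_I(y_1)+\frac14\sum_{i\in I}D_i(x_i).
\end{equation}
Add $3/4$ of \eqref{eq:chi} to $1/4$ of the gap condition. The terms $D_i$ cancel, and maximizing over
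$x$ gives $f^*\le f(\tilde y')\le\frac34F_I(y_1)+\frac14(f^*+C_1\Gamma)$. With \eqref{eq:FI},
\begin{equation}\label{eq:FW}
f^*-(C_0+C_1/3)\Gamma\le F_W^*\le f^* .
\end{equation}
This gives the new value condition, if $C_2$ is large enough in terms of $C_0$ and $C_1$.

\paragraph{Certificate.}
Let $y^\dagger$ minimize $F_W$ over $\Y$. By first-order optimality, the summands of $F_W$ have
subgradients $x_i^\dagger\in K_i$ at $\theta_i(y^\dagger)$ such that $y^\dagger$ minimizes
$\Lambda(x^\dagger,\cdot)$ over $\Y$. Each summand is convex and vanishes at $0$, so it is at most
$\theta_i(y^\dagger)^\top x_i^\dagger$ at $\theta_i(y^\dagger)$. Therefore
\begin{equation}\label{eq:cert}
\min_{y\in\Y}\Lambda(x^\dagger,y)\ge F_W^* .
\end{equation}

Let $\rho_i=\|M_i'A_i(y_1-y^\dagger)\|/\mu'$. By the same optimality condition, the Bregman divergences
of the summands between $y_1$ and $y^\dagger$ add up to at most $F_W(y_1)-F_W^*\le\Delta$. For
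$i\in I\setminus W$, let $\rho_i^\dagger$ be the analogue of $\rho_i$ with the covariance taken at
$y^\dagger$. By Lemma~\ref{lem:psi}(b), the $i$-th divergence is at least
$\mu'(\rho_i^\dagger-\log(1+\rho_i^\dagger))$, and $\rho_i\le3\rho_i^\dagger$ if
$\rho_i^\dagger\le1/2$. Hence
\[
\sum_{i\in I\setminus W}\min\{1,(100\rho_i)^2\}=O(\Delta/\mu).
\]
Apply Lemma~\ref{lem:peel} to the matrices $100M_i'A_i/\mu'$ with $s=\Theta(\Delta/\mu)$, and discard
the $\Ot(ndk/R)$ peeled blocks. This does not require knowing $y^\dagger$. Every survivor has
$\rho_i\le0.01$, so $\|(M_i')^{-1}(x_i^\dagger-p_i')\|\le0.1$ by Lemma~\ref{lem:psi}(b). By
\eqref{eq:FW} and \eqref{eq:cert}, $x^\dagger$ is a certificate for the new state.

\paragraph{Geometry.}
Also discard every survivor with $D_i(p_i')>R\mu/(C_3k)$, for a large constant $C_3$. Let $I'$ be the
set that remains.

To count the discarded blocks, let $p,\Sigma$ be the exact moments of $\pi_{Q_i,\theta_i(y_1)/\mu'}$.
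Since $D_i\ge0$ on $p+\Sigma^{1/2}\B$,
\begin{equation}\label{eq:D}
|D_i(u)-D_i(p)|\le D_i(p)\,\|u-p\|_{\Sigma^{-1}}\quad\text{for all }u .
\end{equation}
So for a survivor, $D_i(p_i')$ and $D_i(x_i^\dagger)$ are both within a factor $2$ of $D_i(p)$. The old
gap condition at $x^\dagger$, together with \eqref{eq:FW} and \eqref{eq:cert}, gives
$\sum_{i\in I}D_i(x_i^\dagger)=O(\Gamma)$. Thus only $\Ot(nk/R)$ blocks are discarded here.

Let $i\in I'$ and $\theta=\theta_i(y_1)/\mu'$. By Lemma~\ref{lem:cap}(a) and \eqref{eq:D}, we have
$D_i\le O(k)D_i(p)<R\mu$ on $\Cp(Q_i,\theta,n_i)$. Consider the convex set
$\{u\in K_i:\theta^\top u\ge h_{Q_i}(\theta)-n_i\}$. It contains this cap, and it has no point with
$D_i=R\mu$, because such a point would lie in the cap. So it is contained in $Q_i$. Consequently
$\Cp(K_i,\theta,n_i)\subseteq Q_i$, and Lemma~\ref{lem:cap}(b) gives the new geometry condition.

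\paragraph{Gap.}
For $i\in I'$, we just saw that $Q_i$ contains the maximizers of $\theta_i(y_1)$ over $K_i$. So
$\chi_i=h_i$ at $\theta_i(y_1)$. Writing $D_i'$ for the depth function of the new state,
\eqref{eq:chi} improves to
\[
\Lambda(x,y_1)+\sum_{i\in I'}D_i'(x_i)\le F_I(y_1)+\frac14\sum_{i\in I}D_i(x_i).
\]
The same combination as before, with \eqref{eq:FI}, yields
\[
\Lambda(x,\tilde y')+\frac34\sum_{i\in I'}D_i'(x_i)\le f^*+\frac{3C_0+C_1}4\,\Gamma .
\]
For $C_1\ge3C_0$, the right side is at most $f^*+C_1\mu'nL$.

The work beyond Lemma~\ref{lem:lazy} consists of the roundings, the products $M_i'A_i$ and one peeling.
It fits within \eqref{eq:budget}.
\end{proof}

\section{Heavy Hitters for Convex Gauges}

\subsection{Estimating One Gauge}

\begin{lemma}\label{lem:estimate}
Let $P\subseteq\R^\nu$ be $R$-round and let $z\in\R^\nu$. Let $G,G'$ be independent $j\times\nu$
standard Gaussian matrices, where $CL\le j<\nu$ for a large constant $C$. From $Gz$ and $G'z$ we can
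compute, in time $\Ot(k^{O(1)})$, numbers $\widehat N$ and $\sigma$ such that whp
\[
|\widehat N-h_P(z)|\le\beta R\sigma\qquad\text{and}\qquad\sigma\le\beta\,h_P(z)/j,
\]
where $\beta=\Ot(1)$ is a known quantity.
\end{lemma}

\begin{proof}
Write $N=h_P(z)$. Minimize $h_P$ on the affine space $\{z':Gz'=Gz\}$ to within a factor $2$. This is a
convex program in dimension at most $\nu$, and its objective is within a factor $O(R)$ of the Euclidean
norm. The result $z'$ has $h_P(z')\le2N$. Let $e=z-z'$. We know $G'e$, so we can set
\[
\sigma=\|G'e\|/j,\qquad \hat z=z'+(G')^\top G'e/j,\qquad \widehat N=h_P(\hat z).
\]
We may assume $e\ne0$.

Let $P^\circ=\{h_P\le1\}$ and $Z=P^\circ-P^\circ$. Then $e\in2NZ\cap\ker G$, and
$\E\,h_Z(g)=2\,\E\|g\|_P=\Ot(1)$. Lemma~\ref{lem:geom}(d) gives $\|e\|=\Ot(N/\sqrt j)$.

Condition on $G$, which fixes $e$. Then $a=G'e/\|e\|$ is a standard Gaussian in $\R^j$. Whp
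$\big|\|a\|^2-j\big|=O(\sqrt{jL})$ and $\|a\|=\Theta(\sqrt j)$. So $\sigma=\|e\|\|a\|/j=\Ot(N/j)$.

Splitting the rows of $G'$ along $e$ and $e^\perp$ gives
\[
\hat z-z=\Big(\frac{\|a\|^2}j-1\Big)e+\sigma g^\perp,
\]
where $g^\perp$ is a standard Gaussian in $e^\perp$. The first term has norm $O(\sigma\sqrt L)$, and
$h_P$ is $O(R)$-Lipschitz. By Jensen's inequality, $\E\,h_P(\pm g^\perp)\le\E\,h_P(g)=\Ot(R)$. Gaussian
concentration then gives $h_P(\pm g^\perp)=\Ot(R)$ whp. Hence $h_P(\pm(\hat z-z))=\Ot(R\sigma)$, and
the first claim follows by subadditivity.
\end{proof}

\subsection{Locating the Heavy Blocks}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
Build the sketch of Lemma~\ref{lem:hh}. For each block $i$ and each power of two $j$ with
$CL\le j<n_i$, draw $G,G'$ as in Lemma~\ref{lem:estimate}, and store $GB_i$ and $G'B_i$. These matrices
have $O(n_i)$ rows in total, so computing them takes time $O(\MM(n_i,n_i,d))$.

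Consider a query, and write $N_i=h_{P_i}(B_iw)$. By roundness, $\sum_i\|B_iw\|\le s/0.9$, and
$N_i\ge\alpha R/2$ implies $\|B_iw\|=\Omega(\alpha)$. So Lemma~\ref{lem:hh}, applied to a multiple of
$w$, gives $\Ot(s/\alpha)$ candidates that include all such blocks.

For each candidate, apply Lemma~\ref{lem:estimate} to $z=B_iw$ for increasing $j$, at cost
$\Ot(jd+k^{O(1)})$ each. Drop the candidate as soon as $\widehat N+\beta R\sigma<\alpha R/2$. If this
never happens, compute $B_iw$ and $N_i$ directly, and report $i$ if $N_i\ge\alpha R$.

A dropped block has $N_i<\alpha R/2$, so the answer is correct. It is determined by the query, so the
argument after Lemma~\ref{lem:hh} covers adaptive queries.

\paragraph{Running time.}
We have $\widehat N+\beta R\sigma\le N_i+2\beta^2RN_i/j$. If $N_i<\alpha R/4$, the block is dropped by
the time $j\ge8\beta^2N_i/\alpha$. If $N_i\ge\alpha R/4$, then $n_i\le R\le4N_i/\alpha$. In both cases
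we compute $\Ot(1+N_i/\alpha)$ inner products with $w$, including those of a direct evaluation. Summing
over the candidates and using $\sum_iN_i\le s$ completes the proof.
\end{proof}

\section{Implementation and Runtime Analysis}

\subsection{Initial and Final Point}

For the initial state, take $y_0=\tilde y=0$, $V_0=0$ and $I=[m]$. Choose a moderate $\mu$ that is much
larger than $|\Lambda(x,y)|$ and $\sum_iD_i(x_i)$ for all $x\in K$ and $y\in\Y$. Let $(p_i,M_i)$ be a
$0.01$-rounding of $\pi_{K_i,-c_i/\mu}$. Lemma~\ref{lem:cap}(b) gives the geometry condition. The other
three conditions hold by the choice of $\mu$, with certificate $x_i=p_i$.

\begin{lemma}[Final point]\label{lem:final}
To obtain the output of Theorem~\ref{thm:main}, it suffices to minimize $f$ over $\Y$ to a moderate
error $\delta$, for one instance with block dimensions $n_i+1$ and moderate parameters. The additional
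time is $\Ot(nd+nk^{O(1)}+d^3)$.
\end{lemma}

\begin{proof}
Let $\lambda=\eps/(4n\kappa^2)$, $U=6n\kappa^2/\eps$ and $\Y=U\B$. Replace $K_i$ by
\[
\{(u,r):u\in K_i,\ \|u\|^2\le r\le k\kappa^2+2\},
\]
where $r$ has cost $\lambda$ and a zero row in $A$. In terms of the original data, the dual function
becomes
\[
f(y)=\max_{x\in K}\big\{\Lambda(x,y)-\lambda\|x\|^2\big\}.
\]
The maximizer $x(y)$ is unique, and $\nabla f(y)=A^\top x(y)-b$ is Lipschitz with constant
$\beta=\|A\|^2/(2\lambda)$.

Suppose $f(y)\le f^*+\delta$. Let $x=x(y)$ and $\gamma=y^\top\nabla f(y)+U\|\nabla f(y)\|$. Move a
$\sqrt\delta$ fraction of the way from $y$ to the minimizer over $\Y$ of the linearization of $f$. This
decreases $f$ by at least $\sqrt\delta\,\gamma-2\beta U^2\delta$. Hence
$\gamma\le\sqrt\delta(1+2\beta U^2)\le\eps/4$ for a moderate $\delta$. Substituting an optimum of
\eqref{eq:erm} in the definition of $f$ gives $f(y)\ge-\OPT-\eps/4$. Therefore
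\[
c^\top x+\lambda\|x\|^2+U\|A^\top x-b\|=\gamma-f(y)\le\OPT+\eps/2 .
\]
Since $|c^\top x|\le n\kappa^2$ on $K$, both guarantees hold with $\eps/2$. By strong concavity,
Lemma~\ref{lem:local}(a) finds a point of $K$ within any moderate distance of $x(y)$, one block at a
time.

Now assume the additional hypotheses. Mixing an optimum with a small multiple of the interior feasible
point gives an $\eps/2$-optimal feasible point at moderate distance from the boundary. It lies in the
product of the sets $o_i+(1-\eta)(K_i-o_i)$, for a known moderate $\eta$. Solve this smaller instance
to accuracy $\eps'$. The output $x$ has distance at least $\eta/\kappa$ from the boundary of $K$.

Leverage score sampling \cite{CLM15}, with all probabilities at least $1/n$, gives a diagonal matrix
$0\preceq D\preceq nI$ with $\Ot(d)$ nonzero entries and $A^\top DA\succeq\frac12A^\top A$. Subtract
$DA(A^\top DA)^{-1}(A^\top x-b)$ from $x$. This makes the equations exact and moves $x$ by at most
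$2^{O(L)}\eps'$. For a small enough moderate $\eps'$, the result is in $K$ and is $\eps$-optimal.
\end{proof}

\subsection{Overall Runtime Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from the initial state and apply Lemma~\ref{lem:step} until $C_1\mu nL\le\delta$. This takes
$O(L)$ steps. Each step removes $\Ot(ndk/R)$ light blocks, a bound that does not depend on how many
were removed earlier. So $m-|I|=\Ot(ndk/R)$ throughout, and the total time is \eqref{eq:budget}. The gap
condition gives $f(\tilde y)\le f^*+\delta$, and Lemma~\ref{lem:final} produces $x$.
\end{proof}

\section{A Faster Algorithm for Small Blocks}

We now prove Theorem~\ref{thm:small}. By Lemma~\ref{lem:final} and binary search, it suffices to solve
the following problem. Given $V$, find $y\in\Y$ with $f(y)\le V+\delta$, or conclude that
$f^*>V-\delta$.

\subsection{Potential Function Setup}

The algorithm maintains $w=(Y,T)\in\R^{d+1}$, a nonnegative combination of vectors $\bar v$ with
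$v\in\Y$. Initially $w=0$. Let $\psi_i=\psi_{K_i}$, $\Theta_i=\bar A_iw$ and
\[
\Phi(w)=\sum_i\psi_i(\Theta_i)-b^\top Y-VT .
\]
Then $\Phi(0)=0$. For $0<T\le2^{O(L)}$, Lemma~\ref{lem:psi}(a) gives
\begin{equation}\label{eq:pot}
T\,\big(f(Y/T)-V\big)\le\Phi(w)+O(nL).
\end{equation}

Set $s_0=CL$ for a large constant $C$, and $\gamma=1/(2s_0)$, $\xi=\gamma/16$, $J=m/d$. To
\emph{refresh} block $i$, we record $\widehat\Theta_i=\Theta_i$ and compute a $\xi$-rounding
$(p_i,M_i)$ of $\pi_{K_i,\Theta_i}$. We also update the sum $\sum_ip_i^\top\bar A_i$, and store
$B_i=M_i\bar A_i$ in the sketch of Lemma~\ref{lem:hh}. A refresh costs $\Ot(k^{O(1)}d)$.

All blocks are refreshed at the start, and we will maintain
\begin{equation}\label{eq:inv}
\|M_i(\Theta_i-\widehat\Theta_i)\|\le\xi .
\end{equation}
Lemma~\ref{lem:psi}(b,c,d) then gives, for all $z$,
\begin{align}
h_i(z)&\ge p_i^\top z+\tfrac12\|M_iz\|,\label{eq:lower}\\
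\psi_i(\Theta_i+z)-\psi_i(\Theta_i)&\le p_i^\top z+4\xi\|M_iz\|\qquad\text{if }\|M_iz\|\le\xi,
\label{eq:slow}\\
\psi_i(\Theta_i+z)-\psi_i(\Theta_i)&\le h_i(z)-\tfrac14\min\{1,\|M_iz\|\}.\label{eq:fast}
\end{align}

\subsection{Analysis of One Round}

Run one instance of Lemma~\ref{lem:cp}, and let $v$ be its current proposal. Put $r_i=\|B_i\bar v\|$,
$\sigma(\eta)=\sum_i\min\{1,\eta r_i\}$, and $\eta_{\max}=\Theta(nL/\delta)$. A round has four parts,
and all samples in it are fresh.
\begin{enumerate}
\item Find $\eta\le\eta_{\max}$ with $\sigma(\eta)\le2J$, such that $\sigma(\eta)\ge J/4$ or
$\eta=\eta_{\max}$. To do so, estimate $\sigma(2^{-j}\eta_{\max})$ for $0\le j\le O(L)$ from $\Ot(d)$
uniformly random blocks, and take the largest step size whose estimate is at most $J$. This works whp,
by a Chernoff bound and $\sigma(2\eta)\le2\sigma(\eta)$.
\item Find $E=\{i:\eta r_i>\xi\}$ using Lemma~\ref{lem:hh} with $s=1+2J/\xi$. For $i\in E$, compute a
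maximizer $x_i$ of $\theta_i(v)$ over $K_i$.
\item Sample each $i\notin E$ independently with probability $q=\min\{1,dL^{C'}/J\}$, for a large
constant $C'$. If $q<1$, apply Lemma~\ref{lem:peel} to the sample with $s=s_0$ and remove the peeled
blocks. Call the remaining set $Z$.
\item For $i\in Z$, let $e_i$ be a unit vector with $e_i^\top B_i\bar v=r_i$. Define
\[
\ell(y)=\sum_{i\in E}x_i^\top\theta_i(y)+\sum_{i\notin E}p_i^\top\theta_i(y)
+\frac\gamma q\sum_{i\in Z}e_i^\top B_i\bar y-b^\top y-V .
\]
If $\ell(v)\ge0$, cut with $\ell$. Otherwise take the \emph{step} $w\leftarrow w+\eta\bar v$, and keep
$v$ as the proposal.
\end{enumerate}

\begin{lemma}\label{lem:round}
Fix a minimizer $y^*$ of $f$ over $\Y$ in advance. Whp, $\ell(y^*)\le f^*-V+\delta/2$, and a step changes
$\Phi$ by at most $-\gamma\sigma(\eta)/4+\gamma J/40$.
\end{lemma}

\begin{proof}
Let $r_i^*=\|B_i\bar y^*\|$ and $a=\delta+\sum_{i\notin E}r_i^*$. The sum of $\min\{1,r_i^*/(qa)\}$
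over the sample has mean at most $1$, so whp it is at most $s_0$. By Lemma~\ref{lem:peel}, or trivially
if $q=1$, every $i\in Z$ has $r_i^*\le qa$. Hence $\sum_{i\in Z}r_i^*\le s_0qa$, and the sampled term
of $\ell(y^*)$ is at most $a/2$. Now \eqref{eq:lower} gives the first claim.

Let $\sigma'=\sum_{i\notin E}\eta r_i$. Each term is at most $1$, and $\Ot(d)$ sampled blocks are
peeled. By a Chernoff bound and the choice of $q$,
\[
\frac1q\sum_{i\in Z}\eta r_i\ge\frac{\sigma'}2-\frac J{40}.
\]
Apply \eqref{eq:fast} on $E$ and \eqref{eq:slow} off $E$, and use $\ell(v)<0$. The change in $\Phi$ is
at most
\[
-\gamma\Big(\frac{\sigma'}2-\frac J{40}\Big)+4\xi\sigma'-\frac{\sigma(\eta)-\sigma'}4
\le-\frac{\gamma\sigma(\eta)}4+\frac{\gamma J}{40}.\qedhere
\]
\end{proof}

\subsection{Overall Runtime Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
If the cutting plane method halts, then $f^*>V-\delta$ by Lemmas~\ref{lem:cp} and \ref{lem:round}.
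Otherwise we return $Y/T$ after the first step with $\eta=\eta_{\max}$, or after
$t_{\max}=\Theta(nL/(\gamma J))=\Ot(kd)$ steps. Each step with $\eta<\eta_{\max}$ decreases $\Phi$ by
at least $\gamma J/40$. In the first case $\Phi\le n$ and $T\ge\eta_{\max}$. In the second case the
right side of \eqref{eq:pot} is negative. Either way, $f(Y/T)\le V+\delta$.

\paragraph{Maintaining the roundings.}
We use dyadic windows, as in \cite{BLSS20,LPT25}. Let $\xi'=\xi/(2\log_2(2t_{\max}))$, and let $w_t$ be
the value of $w$ after step $t$. After this step, refresh the blocks in $E$. Then, for each $2^j$
dividing $t$, refresh every block that has not been refreshed during steps $t-2^j+1,\dots,t$ and
satisfies
\[
\|B_i(w_t-w_{t-2^j})\|\ge\xi' .
\]
The time since the last refresh of a block splits into at most $2\log_2(2t_{\max})$ such windows. This
proves \eqref{eq:inv}.

Between two consecutive refreshes, a block contributes at least $\xi'$ to the sum of $\sigma(\eta)$
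over all steps. That sum is at most $2Jt_{\max}=\Ot(n)$, so there are $\Ot(n)$ refreshes.

We find the blocks to refresh using Lemma~\ref{lem:hh}. By the triangle inequality, a valid parameter
$s$ is $1+2^{j+1}J/\xi'$ plus the number of blocks refreshed during the window. These parameters sum to
$\Ot(n+t_{\max})$.

\paragraph{Running time.}
Refreshes and window queries cost $\Ot(k^{O(1)}(nd+d^2))$. There are $\Ot(kd)$ rounds. Each examines
$\Ot(J+d^2)$ blocks and costs $\Ot(k^{O(1)}(Jd+d^3))$. Since $J=m/d$, the total is
$\Ot(k^{O(1)}(nd+d^4))$.
\end{proof}

\appendix
\section{Deferred Proofs from Preliminaries}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:psi}]
The bound $\psi\le h_Q$ is immediate. For the lower bound, shrink $Q$ by the factor
$(1+\|\theta\|\operatorname{diam}Q)^{-1}$ towards a maximizer of $\theta$. On this copy,
$\theta^\top u\ge h_Q(\theta)-1$. The last claim of (a) is \cite[Lemma 4.1]{KV06}.

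Bubeck and Eldan \cite{BE15} prove that $\psi$ is self-concordant, that is,
$|\nabla^3\psi(\theta)[z,z,z]|\le2\rho^3$. Part (b) lists standard consequences
\cite[Section 4.1]{Nes04}.

From the definition, $\psi(\theta'+z')\le\psi(\theta')+h_Q(z')$ for all $\theta',z'$. Combine this with
(b) for $tz$, divide by $t$, and let $t\to\infty$. We get $h_Q(z)\ge p^\top z+\rho$, which is (c).

For (d), let $t=\min\{1,1/(2\rho)\}$. By (b) and (c),
\[
\psi(\theta+tz)-\psi(\theta)\le t\,p^\top z+(t\rho)^2\le t\,h_Q(z)-t\rho/2 .
\]
The remaining step $(1-t)z$ adds at most $(1-t)h_Q(z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hh}]
If $s\ge m$, return all indices. Otherwise round $s$ up to a power of two. For each such value, keep
$O(L)$ independent copies of the following sketch. Hash the blocks into $1000s$ buckets, and draw
standard Gaussians $g_i\in\R^{n_i}$. For each bucket and each bit position of the index, store the sum
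of $g_i^\top B_i$ over the members whose bit is $0$, and the sum over those whose bit is $1$.

To answer a query, multiply all stored sums by $w$. Output one index per bucket, choosing each bit
according to which of the two results has the larger absolute value. The time bounds are immediate.

Fix $i$ with $\|B_iw\|\ge1$. By Markov's inequality, with probability at least $0.9$ the other members
$i'$ of its bucket have $\sum_{i'}\min\{1,\|B_{i'}w\|\}\le0.01$. Given this,
$\sum_{i'}|g_{i'}^\top B_{i'}w|\le0.1$ with probability at least $0.9$. Independently,
$|g_i^\top B_iw|\ge1/2$ with probability at least $0.6$. When all three events occur, every bit of $i$
is decoded correctly. Whp this happens in some copy.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
Let $2^r$, with $r=O(L)$, be the bound in (b). Repeat the following $r+1$ times. Let
$G=\sum B_i^\top B_i$, summed over the remaining blocks. Using \cite{CLM15}, compute in time
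$\Ot(n'd+d^3)$ a matrix $\widetilde G$ with $G\preceq\widetilde G\preceq2G$, and overestimates of the
scores $\operatorname{tr}(B_iG^+B_i^\top)$ that sum to $O(d)$. Peel the $O(ds)$ blocks whose estimate
exceeds $1/(4s)$. Every survivor satisfies $B_i^\top B_i\preceq G/(4s)$. Let $H=\widetilde G/(4s)$,
taken from the last repetition. This gives (a).

Let $w$ be as in (b). Suppose that before some repetition, all remaining blocks have $\|B_iw\|\le a$,
where $a\ge1$. Then $w^\top Gw\le a^2s$, so the survivors have $\|B_iw\|\le a/2$. Before the last
repetition we may therefore take $a=1$, which gives $\|w\|_H^2\le1/2$.
\end{proof}

\end{document}
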